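\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[breaklinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[equation]{Corollary}\newtheorem*{cor*}{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Con}{Con}

\title{The Maximum Rank of High-Order Tensors over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

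\begin{document}
\begin{abstract}
Every boolean function of $d$ variables is an exclusive-or of conjunctions of literals. The number of conjunctions needed in the worst case has been studied since the work of Even, Kohavi and Paz~\cite{ekp} in 1967, and is known up to a constant factor. We determine it asymptotically: it is $(1+o(1))\,2^d/(d\lg(3/2))$.

This number is the maximum rank of a $2\times\cdots\times2$ tensor over $\F_2$. More generally, for every fixed finite field $\F_q$ and fixed $n\ge2$, we show that the maximum rank of an $n\times\cdots\times n$ tensor of order $d$ is $(1+o(1))\,n^d/(\gamma d)$ as $d\to\infty$, where $\gamma=\log_q\frac{q^n-1}{n(q-1)}$. Thus the counting lower bound is asymptotically exact, even for the hardest tensor.

The proof constructs random sums of rank-one tensors with almost the largest possible entropy. It uses the polynomial Freiman--Ruzsa theorem, polarization, and a container lemma for the rank-one tensors in a subspace.
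\end{abstract}
\maketitle

\section{Introduction}

One of the first questions to ask about a model of computation is how expensive its hardest function is. Counting the small devices gives a lower bound. For boolean circuits and formulas, Lupanov showed that this bound is asymptotically attained (see~\cite{jukna}). Such a theorem says that the model wastes almost none of its description length, and it is harder to prove when the model leaves little room for decoding a compressed description.

We study this question for sums of products. An \textit{exclusive-or sum of products} (ESOP, also called a polynomial normal form) writes a function $f:\{0,1\}^d\to\F_2$ as a sum modulo 2 of conjunctions of literals. Its \textit{size} is the number of conjunctions. This is a standard two-level model in logic synthesis, and in reversible logic each conjunction corresponds to one generalized Toffoli gate. Let $L(d)$ be the least size that suffices for every function of $d$ variables.

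ESOP size is a case of \textit{tensor rank}. An order-$d$ tensor over a field $\F$ is an element of $(\F^n)^{\otimes d}$, or equivalently an $\F$-valued function of $d$ variables that each take $n$ values. Its rank is the least number of products $f_1(x_1)\cdots f_d(x_d)$ that sum to it. When $n=2$ and $\F=\F_2$, the non-zero functions of one variable are $x$, $1+x$ and $1$, so these products are exactly the conjunctions. Hence $L(d)$ is the maximum rank in $(\F_2^2)^{\otimes d}$.

Over the complex numbers, the rank of a general tensor can be found by studying tangent spaces. Over a fixed finite field this does not work, as the decompositions it produces need not be defined over the field. We use entropy instead.

\section{Prior Work}

Even, Kohavi and Paz~\cite{ekp} showed by counting that $L(d)\ge 2^d/(d\lg3)$, where $\lg$ is the logarithm to base 2. Kirichenko~\cite{kirichenko} proved $L(d)=O(2^d\lg d/d)$ by a construction that turns an asymmetric covering of the cube into an ESOP. Inserting the coverings of Cooper, Ellis and Kahng~\cite{cek} removes the logarithm, so $L(d)=\Theta(2^d/d)$. As far as we know, the leading constant had not been determined. A typical point of the cube has about $d/2$ neighbors above it, so an asymmetric covering has at least $(2-o(1))2^d/d$ points. The true constant turns out to be smaller than 2.

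Counting bounds for the maximum tensor rank over finite fields go back at least to Howell~\cite{howell}. Much more is known over the complex numbers. Abo, Ottaviani and Peterson~\cite{aop} showed that the generic rank in $(\mathbb{C}^n)^{\otimes d}$ is asymptotic to the parameter count $n^d/(d(n-1)+1)$. Blekherman and Teitler~\cite{bt} showed that the maximum rank is at most twice the generic rank. For order three, Buczy\'nski and Micha{\l}ek~\cite{bm} recently showed that the ratio tends to one as $n\to\infty$. These results give no upper bound over a fixed finite field.

\section{Our Results}

We determine the maximum rank for every finite field and every side length, as the order grows.

\begin{thm*}[Theorem~\ref{thm:main}]
Fix a prime power $q$ and an integer $n\ge2$, and let $\gamma=\log_q\frac{q^n-1}{n(q-1)}$. As $d\to\infty$, the maximum rank of a tensor in $(\F_q^n)^{\otimes d}$ is
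\[(1+o(1))\frac{n^d}{\gamma d}.\]
All but a vanishing fraction of the tensors have rank asymptotic to the same quantity.
\end{thm*}

\begin{cor*}[Corollary~\ref{cor:esop}]
$L(d)=(1+o(1))\dfrac{2^d}{d\lg(3/2)}=(1.7095\ldots+o(1))\dfrac{2^d}{d}$.
\end{cor*}

Since $\gamma<n-1$, the answer always exceeds the complex generic rank by a constant factor. In coding terms, the theorem says that the dual of the $d$-th tensor power of a simplex code has covering radius asymptotic to the sphere-covering bound.

The lower bound is the usual count, done with unordered summands (Section~\ref{sect:count}). The work is in the upper bound. In Section~\ref{sect:axis} we extend Kirichenko's construction to show that we may give our tensors one extra axis, of length about $d^{2/3}$, at negligible cost. The extra axis also reduces the worst case to the average case.

Next, we take a random sum of rank-one tensors and expose its layers along the extra axis one at a time. By the entropic polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{ggmt1,ggmt2}, a late layer is close to uniform on a coset of a subgroup determined by the earlier layers. This nearly confines the summands to a small subspace. Section~\ref{sect:container} shows that such a subspace leaves few possibilities for them. Hence the sum retains almost all the entropy of its summands.

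This argument needs the number of summands to be well below the target. In Section~\ref{sect:sources} we pack many such sums together, losing little entropy, until they nearly fill the space. Section~\ref{sect:main} converts this into a bound on the rank of every tensor.

Several ideas are borrowed. Polarization is due to Ar{\i}kan~\cite{arikan}, and we analyze it with a potential function used by Guruswami and Xia~\cite{gx}. Abbe, Sandon, Shashkov and Viazovska~\cite{assv} combined the Freiman--Ruzsa theorem with a symmetry group to force polarization for Reed--Muller codes, and Lemma~\ref{lem:polar} follows that idea. Lemma~\ref{lem:plunnecke} is Petridis's proof~\cite{petridis} of Pl\"unnecke's inequality, in a linear form like that of Lecouvey~\cite{lecouvey}. The use of small fingerprints to describe containers comes from the container method~\cite{bms,st}.

\section{Definitions and Notation}

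Throughout, $\F=\F_q$ has characteristic $p$, and both $q$ and $n\ge2$ are fixed. Implied constants may depend on them. We set
\[P=\frac{q^n-1}{q-1},\qquad \gamma=\log_q(P/n)>0.\]
The logarithm $\log$, the Shannon entropy $H$ and the mutual information $I$ are taken to base $q$. We index the coordinates of $\F^n$ by $\Sigma=\{0,\ldots,n-1\}$.

\begin{defn}
Let $V_k=(\F^n)^{\otimes k}$. An element of $V_k^M=V_k\otimes\F^M$ is a tensor of order $k+1$, written $Z=[Z_1|\cdots|Z_M]$ in terms of its \textbf{layers} $Z_i\in V_k$. A tensor is \textbf{simple} if it is a tensor product of one vector for each axis. Its \textbf{rank} is the least number of simple tensors that sum to it. We write $\rho(k,M)$ for the maximum rank in $V_k^M$, and $\rho(k)=\rho(k,1)$ for the maximum rank in $V_k$.
\end{defn}

Rank is subadditive. It does not increase when a linear map is applied along an axis, or when several axes are merged into one.

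\begin{defn}
Given $k$, an \textbf{$(M,R)$-source} is a random element of $V_k^M$ whose rank is always at most $R$. It is \textbf{symmetric} if its distribution is invariant under $\GL_n(\F)^k\times\GL_M(\F)$.
\end{defn}

Applying an independent uniform element of this group makes a source symmetric, preserves $M$ and $R$, and does not decrease entropy. We call this \textit{symmetrizing}.

\begin{defn}
The \textbf{Ruzsa distance} between random elements $A,B$ of a finite abelian group is
\[\Delta(A;B)=H(A'-B')-\tfrac12H(A)-\tfrac12H(B),\]
where $A',B'$ are independent copies of $A,B$. It depends only on the two distributions. A subgroup used as an argument stands for its uniform distribution.
\end{defn}

Subgroups are always additive, and need not be $\F$-subspaces. Apart from standard information theory, the one outside result we use is the following. The case $p=2$ is in~\cite{ggmt1} and the general case is in~\cite{ggmt2}.

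\begin{thm}[Entropic Polynomial Freiman--Ruzsa]\label{thm:pfr}
For each prime $p$ there is a constant $C\ge1$ with the following property. For any random elements $A,B$ of a finite vector space over $\F_p$, there is a subgroup $U$ with $\Delta(A;U)\le C\,\Delta(A;B)$.
\end{thm}

\section{The Counting Bound}\label{sect:count}

\begin{prop}\label{prop:count}
For fixed $\epsilon\in(0,1)$, the fraction of tensors in $V_d$ of rank at most $(1-\epsilon)n^d/(\gamma d)$ tends to zero as $d\to\infty$.
\end{prop}
\begin{proof}
There are $S=(q-1)P^d+1$ simple tensors, including zero. Let $R=\lfloor(1-\epsilon)n^d/(\gamma d)\rfloor$. A tensor of rank at most $R$ is the sum of a multiset of $R$ simple tensors, so there are at most $\binom{S+R}{R}\le(e(S+R)/R)^R$ of them. The logarithm of this bound is $R(\gamma d+O(\lg d))$, which is at most $(1-\epsilon/2)n^d$ for large $d$. The total number of tensors has logarithm $n^d$.
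\end{proof}

\section{Tensors with a Long Axis}\label{sect:axis}

We first show that many short axes can simulate one long axis. The layers are eliminated in a triangular order, as in~\cite{kirichenko}.

\begin{lem}[Layer Elimination]\label{lem:elim}
For all $k\ge0$, $j\ge2$ and $M\ge1$,
\[\rho(k+j)\le n^j\left(\frac1M+O\!\left(\frac{\lg j}{j}\right)\right)\bigl(\rho(k,M)+\rho(k)\bigr).\]
\end{lem}
\begin{proof}
The \textit{weight} of $a\in\Sigma^j$ is its number of non-zero coordinates. A \textit{parent} of $a$ is obtained by changing one of them to zero.

There is a set $Q\subseteq\Sigma^j$ of size $O(n^j\lg j/j)$ such that every index outside $Q$ has a parent in $Q$. To see this for large $j$, select each index independently with probability $4\ln j/j$, and then add every index with no selected parent. An index of weight at least $j/4$ is added with probability at most $1/j$, and the other indices form an exponentially small fraction.

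Assign each index outside $Q$ to one of its parents in $Q$. Split the indices assigned to each parent into groups of size $M$, with at most one smaller group. There are at most $n^j/M+|Q|$ groups.

Consider a group $\Lambda$ with parent $a$ of weight $w$. Each $\lambda\in\Lambda$ differs from $a$ in one coordinate $i(\lambda)$. For $y\in\F^\Lambda$, define the simple tensor
\[\hat y=\bigotimes_{i=1}^j\Bigl(e_{a_i}+\sum_{\lambda\in\Lambda:\ i(\lambda)=i}y(\lambda)\,e_{\lambda_i}\Bigr)\in V_j,\]
where $e_0,\ldots,e_{n-1}$ is the standard basis. Let $e_a=\bigotimes_i e_{a_i}$. Then $\hat y-e_a$ agrees with $y$ on $\Lambda$, and vanishes at every other index of weight at most $w+1$.

Now regard $T\in V_k\otimes V_j$ as a family of layers in $V_k$ indexed by $\Sigma^j$. We clear these layers in order of increasing weight. A layer indexed by $Q$ is subtracted on its own, using at most $\rho(k)$ simple tensors. For a group $\Lambda$ with parent $a$, write its current layers as a sum $\sum_v x_v\otimes y_v$ of at most $\rho(k,M)$ simple tensors in $V_k\otimes\F^\Lambda$, and subtract
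\[\sum_v x_v\otimes\hat y_v-\Bigl(\sum_v x_v\Bigr)\otimes e_a.\]
This tensor has rank at most $\rho(k,M)+\rho(k)$. It clears $\Lambda$ and changes no other layer of the same or smaller weight. The process therefore ends with the zero tensor, and
\[\rank(T)\le(n^j/M+|Q|)\bigl(\rho(k,M)+\rho(k)\bigr)+|Q|\rho(k).\qedhere\]
\end{proof}

Taking $k=0$ and $M=n^j$ gives Kirichenko's bound for general $n$ and $q$. We will use it for error terms.

\begin{cor}\label{cor:crude}
$\rho(j)=O(n^j\lg j/j)$.
\end{cor}

The long axis also lets us reuse one random shift many times.

\begin{lem}\label{lem:worst}
Let $S$ be uniform in $V_k^M$. For every $t\ge1$, we have $\rho(k,tM)\le(t+1)\,\E\rank(S)$.
\end{lem}
\begin{proof}
Split $T\in V_k^{tM}$ into pieces $T^1,\ldots,T^t\in V_k^M$. Then
\[T=[T^1+S|\cdots|T^t+S]-[S|\cdots|S].\]
The last tensor is the image of $S$ under a linear map on the long axis. Thus $\rank(T)\le\sum_i\rank(T^i+S)+\rank(S)$. Each $T^i+S$ is uniform, so taking expectations gives the claim.
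\end{proof}

\section{Simple Tensors in a Subspace}\label{sect:container}

Fix $k$, and write $V=V_k$ and $N=n^k$. Choose a non-zero representative on each of the $P$ lines of $\F^n$. Let $X\subseteq V$ be the set of the $P^k$ tensor products of representatives.

A subspace of $V$ may contain exponentially many more points of $X$ than its dimension. We show that most of these points then lie in a subspace with a short description.

\begin{defn}
Partition the $k$ axes into $b=\lceil k/\ell\rceil$ blocks of size at most $\ell$. For each block $j$, factor $V=V^{(j)}\otimes V^{(\bar\jmath)}$ into that block and the remaining axes. Factor $x\in X$ accordingly, as $x=x^j\otimes x^{\bar\jmath}$, into products of representatives. The \textbf{container} of a set $\Phi\subseteq X$ is the subspace
\[\Con(\Phi)=\sum_{x\in\Phi}\sum_{j=1}^b V^{(j)}\otimes x^{\bar\jmath}.\]
It contains $\Phi$ and has dimension at most $|\Phi|\,b\,n^\ell$.
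\end{defn}

For subspaces $\cY,\cA$ of a commutative $\F$-algebra, let $\cY\cA$ denote the span of all products. The following fact is proved in Appendix~\ref{sect:containerproofs}.

\begin{lem}\label{lem:plunnecke}
Let $\cY\ne0$ and $\cA$ be subspaces of a finite-dimensional commutative $\F$-algebra with $\dim\cY\cA\le K\dim\cY$. Then some non-zero subspace $\cY'\subseteq\cY$ satisfies $\dim\cY'\cA^h\le K^h\dim\cY'$ for all $h\ge1$.
\end{lem}

\begin{lem}[Container Lemma]\label{lem:container}
Let $1\le s\le L$, and let $U\subseteq V$ be a subspace of dimension at most $L$. There is a set $\Phi\subseteq X$ with $|\Phi|\le3bs$ such that
\[\bigl|(X\cap U)\setminus\Con(\Phi)\bigr|\le L\bigl(2b(L/s)^{P+1}\bigr)^b.\]
\end{lem}
\begin{proof}
Let $S=X\cap U$, which we may assume is non-empty. We work in the algebra $\F^S$ of functions on $S$. Let $\cA_j$ consist of the linear functions of $x^j$, let $\cR_j$ consist of the linear functions of $x^{\bar\jmath}$, and let $\cB_j$ consist of all functions of $x^j$.

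Then $\cR_j\cA_j$ consists of the linear functions of $x$, so it has dimension at most $L$. Also $\dim\cR_j\le L$, because points of $X$ with linearly independent parts $x^{\bar\jmath}$ are linearly independent. Finally $\cA_j^P=\cB_j$. Indeed, the indicator of one representative among the $P$ representatives is a product of $P$ linear forms, and we can multiply such indicators over the axes of the block.

For each possible value $\sigma$ of $x^j$, let $E_\sigma$ be the span of $\{x^{\bar\jmath}:x\in S,\ x^j=\sigma\}$. For a subspace $Q\subseteq V^{(\bar\jmath)}$, let $\cR_j(Q)\subseteq\cR_j$ be given by the linear forms that vanish on $Q$. Multiplication by $\cB_j$ separates the values of $\sigma$, so
\begin{equation}\label{eq:split}
\dim\cR_j(Q)\cB_j=\sum_\sigma\dim\,(E_\sigma+Q)/Q.
\end{equation}

\underline{Bounding the growth for one block:} We find $Q$ of dimension at most $s$ for which \eqref{eq:split} is at most $(L/s)^PL$. We build a subspace $\cY\subseteq\cR_j$, starting from zero. As long as $\cY$ has codimension greater than $s$, apply Lemma~\ref{lem:plunnecke} to a complement of $\cY$ in $\cR_j$, with $\cA=\cA_j$ and $K=L/s$. Add the resulting subspace $\cY'$ to $\cY$. Each of these summands has $\dim\cY'\cB_j\le(L/s)^P\dim\cY'$, and their sum is direct. At the end, $\dim\cY\cB_j\le(L/s)^PL$. Since $\cR_j$ is the dual of $\sum_\sigma E_\sigma$, we have $\cY=\cR_j(Q)$ for some $Q$ of dimension at most $s$.

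\underline{Replacing $Q$ by a span of points:} Start with $Q_j=0$. As long as some $\sigma$ satisfies
\[\alpha:=\dim\frac{E_\sigma+Q_j}{Q_j}\ >\ 2\beta,\qquad\text{where }\beta:=\dim\frac{E_\sigma+Q+Q_j}{Q+Q_j},\]
replace $Q_j$ by $Q_j+E_\sigma$. This raises $\dim Q_j$ by $\alpha$, and raises $\dim(Q\cap Q_j)$ by $\alpha-\beta>\alpha/2$. The final $Q_j$ is therefore spanned by at most $2s$ vectors $x^{\bar\jmath}$ with $x\in S$. At that point $\alpha\le2\beta\le2\dim(E_\sigma+Q)/Q$ for every $\sigma$. By \eqref{eq:split},
\begin{equation}\label{eq:oneblock}
\dim\cR_j(Q_j)\cB_j\le2(L/s)^PL.
\end{equation}

\underline{Combining the blocks:} Let $U_0=\sum_jV^{(j)}\otimes Q_j$. Now let $\cY\subseteq\F^S$ be given by the linear forms on $V$ that vanish on $U_0$. For each $j$ we have $\cY\subseteq\cR_j(Q_j)\cA_j$, and hence $\cY\cB_j\subseteq\cR_j(Q_j)\cB_j$. Put $\cB=\sum_j\cB_j$ and $K=2b(L/s)^{P+1}$. By \eqref{eq:oneblock}, $\dim\cY\cB\le Ks$. Also $\cB^b=\F^S$.

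We now delete points from $S$, always restricting $\cY$ and $\cB$ to the remaining set $S'$. The last two properties persist under restriction. If $\dim\cY\ge s$, then Lemma~\ref{lem:plunnecke} gives a non-zero $\cY'\subseteq\cY$ with $\dim\cY'\cB^b\le K^b\dim\cY'$. The left side is the number of points of $S'$ at which some member of $\cY'$ is non-zero. Delete these points. This lowers $\dim\cY$ by at least $\dim\cY'$. Initially $\dim\cY\le L$, so we reach $\dim\cY<s$ after deleting at most $K^bL$ points in total.

At this stage the image of $S'$ in $V/U_0$ spans a space of dimension less than $s$. Let $\Phi$ consist of fewer than $s$ points spanning it, together with the at most $2bs$ points that give the $Q_j$. Then $\Con(\Phi)$ contains $U_0$, and hence contains $S'$.
\end{proof}

\section{Sources of High Entropy}\label{sect:sources}

We keep the notation $V,N,X$, and let $k\to\infty$. Note that $\log|V|=N$. By the counting bound, an efficient source has about $\gamma k$ units of entropy per summand. We construct an efficient source that is also close to having full entropy.

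\subsection{Layers and Subgroups}

We need two general facts, both proved in Appendix~\ref{sect:basic}.

\begin{lem}\label{lem:average}
Let $G=V$ and $\Gamma=\GL_n(\F)^k$, or let $G=V^M$ and $\Gamma=\GL_n(\F)^k\times\GL_M(\F)$. For subgroups $U,U'\subseteq G$ and uniform $g\in\Gamma$,
\[\E\log|U\cap gU'|\le\frac{\log|U|\cdot\log|U'|}{\log|G|}.\]
In particular, a subspace $U\subseteq V$ contains at most a $(\dim U)/N$ fraction of $X$.
\end{lem}

\begin{lem}\label{lem:linear}
Let $Z$ be a random element of $V^M$ whose distribution is $\GL_M(\F)$-invariant. Let $h_i=H(Z_i\mid Z_{<i})$ and $\delta_i=h_{i-1}-h_i$. Then $h_i$ is non-increasing, and $h_i\le H(Z)/i$. For each $2\le i\le M$ there is a subgroup $U_i\subseteq V$, determined by $Z_{<i}$, with
\[H(Z_i\bmod U_i\mid Z_{<i})\le C_0\delta_i,\qquad \E\log|U_i|\le h_i+C_0\delta_i.\]
Here $C_0$ depends only on $p$.
\end{lem}

\subsection{A Sparse Source}

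Set
\[m=\lceil k^{2/3}\rceil,\qquad \ell=\lceil\lg^2k\rceil,\qquad r=n^{k-\ell}.\]

\begin{prop}\label{prop:sparse}
There is an $(m,r)$-source with entropy at least $(1-o(1))\gamma kr$.
\end{prop}
\begin{proof}
Choose $x_1,\ldots,x_r\in X$ and $y_1,\ldots,y_r\in\F^m$ independently and uniformly, and let $Z=\sum_vx_v\otimes y_v$. Let $D$ be the multiset of the $x_v$, and let $W$ be its span. Given $D$, the layers of $Z$ are independent and uniform in $W$. We have
\[H(D)\ge r\log|X|-\log r!\ge r\log(P^k/r)\ge\gamma kr.\]
As $H(Z)\ge H(D)-H(D\mid Z)$, it is enough to show that $H(D\mid Z)=o(kr)$.

\underline{$Z$ nearly determines a small subspace containing $D$:} We have $H(Z)\le r(k\log P+m)=O(kr)$. Thus $h_{\lceil m/2\rceil}=O(kr/m)$, in the notation of Lemma~\ref{lem:linear}. Some $i$ with $\lceil m/2\rceil<i\le m$ therefore satisfies
\[h_i=O(k^{1/3}r),\qquad \delta_i=O(kr/m^2)=O(k^{-1/3}r).\]
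Given $D$ and $Z_{<i}$, the coset $Z_i\bmod U_i$ is uniform in $(W+U_i)/U_i$. Conditioning does not increase entropy, so $\E\log|(W+U_i)/U_i|\le C_0\delta_i$.

Let $\hat U$ be the $\F$-span of $U_i$, so that $\dim\hat U\le\log_p|U_i|$. Let $\Xi$ be a shortest list of points of $D$ that spans $(W+\hat U)/\hat U$, chosen by any fixed rule. Its expected length is at most $C_0\delta_i$, so
\[H(\Xi)\le\log(r+1)+C_0\delta_i\log|X|=o(kr).\]
The subspace $U=\hat U+W$ is determined by $Z$ and $\Xi$, and it contains $D$. Hence
\[H(D\mid Z)\le o(kr)+H(D\mid U).\]
Moreover $\E\dim U=O(k^{1/3}r)$, so $\dim U\le kr$ with probability $1-o(1)$.

\underline{$D$ nearly avoids every container:} Let $s=\lceil r/k^3\rceil$ and $b=\lceil k/\ell\rceil\le k$. There are at most $(|X|+1)^{3bs}=2^{O(r/k)}$ sets $\Phi\subseteq X$ with $|\Phi|\le3bs$. Each has $\dim\Con(\Phi)\le3b^2sn^\ell=O(N/k)$. By Lemma~\ref{lem:average}, such a container holds an $O(1/k)$ fraction of $X$. Let $t=\lceil r/\sqrt k\rceil$. The probability that at least $t$ of the $x_v$ lie in one given container is at most $\binom rt O(1/k)^t\le2^{-t}$ for large $k$. By a union bound, with probability $1-o(1)$ each of these containers holds fewer than $t$ of the $x_v$.

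\underline{$U$ nearly determines $D$:} Suppose that both of the above events occur. Apply Lemma~\ref{lem:container} with $L=kr$, making a fixed choice of $\Phi$ for each $U$. The set $J=(X\cap U)\setminus\Con(\Phi)$ depends only on $U$, and
\[|J|\le kr\cdot k^{O(b)}=2^{O(k/\lg k)}r.\]
All but fewer than $t$ members of $D$ lie in $J$, counted with multiplicity. So, given $U$, the number of possibilities for $D$ is at most
\[(|X|+1)^t\binom{|J|+r}{r}=2^{o(kr)}.\]
The two events fail with probability $o(1)$, and there are never more than $|X|^r$ possibilities for $D$. Conditioning on whether they occur gives $H(D\mid U)=o(kr)$.
\end{proof}

\subsection{Increasing the Density}

The source just constructed is only known to have an $n^{-O(\lg^2k)}$ fraction of full entropy. Placing two copies side by side doubles both the entropy and the number of layers. The next lemma nearly doubles the entropy while adding only $m$ layers.

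\begin{lem}[Doubling]\label{lem:double}
Suppose there is a symmetric $(M,R)$-source with entropy $\eta N$, where $M\ge m$. Then there is a symmetric $(M+m,2R)$-source with entropy at least
\[2\eta N\left(1-O\!\left(\frac{1+\eta}{m}\right)\right).\]
\end{lem}
\begin{proof}
Let $Z,Z'$ be independent copies of the source, and let $g\in\GL_n(\F)^k$ be independent and uniform. We keep the first $m$ layers of the two copies apart, and add the remaining ones:
\[Z^*=[Z_1|\cdots|Z_m|\,gZ'_1|\cdots|gZ'_m|\,Z_{m+1}+gZ'_{m+1}|\cdots|Z_M+gZ'_M].\]
This is an $(M+m,2R)$-source. By the chain rule,
\begin{align*}
H(Z^*)\ge H(Z^*\mid g)&=2\eta N-H(Z,Z'\mid Z^*,g)\\
&\ge2\eta N-\sum_{i>m}H(Z_i\mid Z_i+gZ_i',\,Z_{<i},Z'_{<i},g).
\end{align*}
Let $U_i,U_i'$ be the subgroups that Lemma~\ref{lem:linear} gives for $Z,Z'$. If we also reveal $Z_i\bmod U_i$ and $Z'_i\bmod U'_i$, then $Z_i$ is determined modulo $U_i\cap gU_i'$. Since $U_i$, $U_i'$ and $g$ are independent, Lemmas~\ref{lem:average} and~\ref{lem:linear} bound the $i$-th term by
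\[2C_0\delta_i+(h_i+C_0\delta_i)^2/N.\]
Now $\sum_{i>m}\delta_i\le h_m\le\eta N/m$. For $i>m$ we have $h_i+C_0\delta_i\le(1+C_0)\eta N/m$, and these quantities sum to at most $(1+C_0)\eta N$. The total loss is thus $O(\eta(1+\eta)N/m)$. Symmetrizing $Z^*$ completes the proof.
\end{proof}

\begin{cor}\label{cor:medium}
There is an $(M,R)$-source $Z$ with $m\le M=O(m\lg^2k)$ such that
\[H(Z)\ge(1-o(1))\gamma kR\qquad\text{and}\qquad H(Z)\ge mN/\lg k.\]
\end{cor}
\begin{proof}
Symmetrize the source of Proposition~\ref{prop:sparse}. It has $\eta\ge n^{-\ell}$ for large $k$. Apply Lemma~\ref{lem:double} repeatedly, as long as $\eta<m/\lg k$. For large $k$, each step multiplies $\eta$ by at least $3/2$. So there are $O(\lg^2k)$ steps, and the values of $\eta$ at which they are taken sum to at most $3m/\lg k$. Each step multiplies the ratio of entropy to $R$ by at least $1-O((1+\eta)/m)$. The product of these factors is $1-o(1)$.
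\end{proof}

The remaining polylogarithmic gap is closed by polarization. The next lemma is proved in Appendix~\ref{sect:sourceproofs}.

\begin{lem}[Polarization]\label{lem:polar}
There is a constant $c>0$ with the following property. Suppose there is an $(M,R)$-source with entropy at least $\theta MN$, and let $j\ge1$. Then there are a random tensor $Y=(Y_a)_{a\in\Sigma^j}\in V_j\otimes V^M$, of order $j+k+1$ and of rank always at most $n^jR$, and a fixed set $\Omega\subseteq\Sigma^j$, such that
\[|\Omega|\ge(\theta-e^{-cj})n^j,\qquad H\bigl((Y_a)_{a\in\Omega}\bigr)\ge(|\Omega|-e^{-cj}n^j)MN.\]
\end{lem}

\begin{prop}\label{prop:dense}
There is an $(M,R)$-source with $M=k^{2/3+o(1)}$ and $R\le(1+o(1))MN/(\gamma k)$, whose entropy is at least $(1-O(\lg^{-2}k))MN$.
\end{prop}
\begin{proof}
Let the source of Corollary~\ref{cor:medium} have parameters $(M_0,R_0)$ and entropy $\theta M_0N$. Then $1/\theta=O(\lg^3k)$. Apply Lemma~\ref{lem:polar} with the least $j$ such that $e^{-cj}\le\lg^{-5}k$. Then $n^j=\lg^{O(1)}k$, $|\Omega|\ge(1-o(1))\theta n^j$, and $e^{-cj}n^j=O(|\Omega|/\lg^2k)$.

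Merge the $j$ new axes with the long axis, and keep only the $Y_a$ with $a\in\Omega$. This gives a source with $M=|\Omega|M_0$ layers and the stated entropy. Its rank is at most
\[n^jR_0\le(1+o(1))\frac{n^j\theta M_0N}{\gamma k}\le(1+o(1))\frac{MN}{\gamma k}.\qedhere\]
\end{proof}

\section{From Entropy to Rank}\label{sect:main}

The source of Proposition~\ref{prop:dense} may still miss almost every tensor. We polarize once more, this time keeping the new axes separate. After that, the remaining errors can be repaired directly.

\begin{prop}\label{prop:average}
Let $M$ be as in Proposition~\ref{prop:dense}, and let $j\ge(4/c)\ln k$. A uniform $S\in V_{k+j}^M$ satisfies
\[\E\rank(S)\le(1+o(1))\frac{Mn^{k+j}}{\gamma k}.\]
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:polar} to the source of Proposition~\ref{prop:dense}, and write $K=Mn^{k+j}$. The resulting $Y$ has rank at most $(1+o(1))K/(\gamma k)$. Only an $O(\lg^{-2}k)$ fraction of $\Sigma^j$ lies outside $\Omega$. The entropy of $(Y_a)_{a\in\Omega}$ is within $K/k^4$ of its maximum possible value.

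By Lemma~\ref{lem:coupling}, we can couple $Y$ with $S$ so that their parts indexed by $\Omega$ differ in $O(K/k^2)$ entries on average. Each such entry of $S-Y$ costs one simple tensor. The part of $S-Y$ outside $\Omega$ consists of $O(Mn^j/\lg^2k)$ layers in $V_k$. By Corollary~\ref{cor:crude}, these together cost $O(K/(k\lg k))$ simple tensors. Thus $\E\rank(S-Y)=o(K/k)$.
\end{proof}

\begin{thm}\label{thm:main}
For fixed $q$ and $n\ge2$, we have $\rho(d)=(1+o(1))\,n^d/(\gamma d)$ as $d\to\infty$. A uniformly random tensor in $V_d$ has rank $(1+o(1))\,n^d/(\gamma d)$ with probability $1-o(1)$.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:count}, only the upper bound on $\rho(d)$ remains. Let
\[j=\lceil(4/c)\ln d\rceil,\qquad j'=\lceil d^{9/10}\rceil,\qquad k=d-j-j',\qquad t=\lceil\lg d\rceil,\]
so that $k=(1-o(1))d$. Let $M=d^{2/3+o(1)}$ be as in Proposition~\ref{prop:dense}. Proposition~\ref{prop:average} and Lemma~\ref{lem:worst} give
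\[\rho(k+j,tM)\le(1+o(1))\frac{tMn^{k+j}}{\gamma d}.\]
By Corollary~\ref{cor:crude}, $\rho(k+j)$ is negligible compared with the right side. Also $(\lg j')/j'=o(1/(tM))$. Lemma~\ref{lem:elim} now yields
\[\rho(d)\le(1+o(1))\frac{n^{j'}}{tM}\cdot\frac{tMn^{k+j}}{\gamma d}=(1+o(1))\frac{n^d}{\gamma d}.\qedhere\]
\end{proof}

For $q=n=2$ we have $\gamma=\lg(3/2)$, which gives the following.

\begin{cor}\label{cor:esop}
Every boolean function of $d$ variables has an ESOP of size at most $(1+o(1))\,2^d/(d\lg(3/2))$. Almost all functions require size $(1-o(1))\,2^d/(d\lg(3/2))$.
\end{cor}

\begin{rmk}
The proof does not give an efficient algorithm for finding these decompositions. It also needs the order to grow, since Lemma~\ref{lem:elim} spends many short axes to obtain the long one. It therefore does not determine the maximum rank over a finite field when $d$ is fixed and $n\to\infty$.
\end{rmk}

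\begin{thebibliography}{99}

\bibitem{assv} E. Abbe, C. Sandon, V. Shashkov, and M. Viazovska, \emph{Polynomial Freiman--Ruzsa, Reed--Muller codes and Shannon capacity}, arXiv preprint, 2024.

\bibitem{aop} H. Abo, G. Ottaviani, and C. Peterson, \emph{Induction for secant varieties of Segre varieties}, Trans. Amer. Math. Soc. \textbf{361} (2009).

\bibitem{arikan} E. Ar{\i}kan, \emph{Source polarization}, Proc. IEEE International Symposium on Information Theory, 2010.

\bibitem{bms} J. Balogh, R. Morris, and W. Samotij, \emph{Independent sets in hypergraphs}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem{bt} G. Blekherman and Z. Teitler, \emph{On maximum, typical and generic ranks}, Math. Ann. \textbf{362} (2015).

\bibitem{bm} J. Buczy\'nski and M. Micha{\l}ek, \emph{The asymptotics of maximal rank of three-way tensors}, arXiv:2611.34052, 2026.

\bibitem{cek} J. N. Cooper, R. B. Ellis, and A. B. Kahng, \emph{Asymmetric binary covering codes}, J. Combin. Theory Ser. A \textbf{100} (2002).

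\bibitem{ekp} S. Even, I. Kohavi, and A. Paz, \emph{On minimal modulo 2 sums of products for switching functions}, IEEE Trans. Electronic Computers \textbf{EC-16} (1967).

\bibitem{ggmt1} W. T. Gowers, B. Green, F. Manners, and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. \textbf{201} (2025).

\bibitem{ggmt2} W. T. Gowers, B. Green, F. Manners, and T. Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244, 2024.

\bibitem{gx} V. Guruswami and P. Xia, \emph{Polar codes: speed of polarization and polynomial gap to capacity}, IEEE Trans. Inform. Theory \textbf{61} (2015).

\bibitem{howell} T. D. Howell, \emph{Global properties of tensor rank}, Linear Algebra Appl. \textbf{22} (1978).

\bibitem{jukna} S. Jukna, \emph{Boolean Function Complexity: Advances and Frontiers}, Springer, 2012.

\bibitem{kirichenko} K. D. Kirichenko, \emph{An upper bound for complexity of polynomial normal forms of Boolean functions}, Discrete Math. Appl. \textbf{15} (2005).

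\bibitem{lecouvey} C. Lecouvey, \emph{Pl\"unnecke and Kneser type theorems for dimension estimates}, Combinatorica \textbf{34} (2014).

\bibitem{marton} K. Marton, \emph{A simple proof of the blowing-up lemma}, IEEE Trans. Inform. Theory \textbf{32} (1986).

\bibitem{petridis} G. Petridis, \emph{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica \textbf{32} (2012).

\bibitem{st} D. Saxton and A. Thomason, \emph{Hypergraph containers}, Invent. Math. \textbf{201} (2015).

\end{thebibliography}

\appendix

\section{Basic Facts about Entropy and Subgroups}\label{sect:basic}

The Ruzsa distance is non-negative and symmetric, and satisfies the triangle inequality (see~\cite{ggmt1}). For a subgroup $U$ we have
\begin{equation}\label{eq:ruzsa}
\bigl|H(A)-\log|U|\bigr|\le2\Delta(A;U),\qquad H(A\bmod U)\le2\Delta(A;U).
\end{equation}
Both follow because $A$ minus an independent uniform element of $U$ has entropy $H(A\bmod U)+\log|U|$, which is at least $H(A)$ and at least $\log|U|$.

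The next lemma is the entropic Balog--Szemer\'edi--Gowers inequality, in the form given in~\cite{ggmt1}. We include its short proof.

\begin{lem}\label{lem:bsg}
Let $A,B$ be jointly distributed in a finite abelian group, and let $S=A+B$. Then
\[\E_{s\sim S}\,\Delta\bigl((A\mid S=s);(B\mid S=s)\bigr)\le3I(A;B)+2H(S)-H(A)-H(B).\]
\end{lem}
\begin{proof}
Let $(A_1,B_1)$ and $(A_2,B_2)$ be conditionally independent copies of $(A,B)$ given $S$. Put $J=A_1-B_2=A_2-B_1$. By submodularity,
\[H(J)+H(J,A_1,B_1)\le H(J,A_1)+H(J,B_1)\le2H(A)+2H(B).\]
The triple $(J,A_1,B_1)$ determines both copies, so its entropy is $2H(A,B)-H(S)$. Hence $H(J)\le H(S)+2I(A;B)$. The left side of the claim equals $H(J\mid S)-H(A,B)+H(S)$, and the result follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
The layers are exchangeable, so the $h_i$ are non-increasing. They sum to $H(Z)$, so $h_i\le H(Z)/i$.

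Let $A=Z_i$ and $B=Z_{i-1}-Z_i$. By invariance, $(Z_{<i-1},A,B)$ has the same distribution as $(Z_{<i-1},Z_{i-1},Z_i)$. Thus, conditioned on $Z_{<i-1}$, each of $A$, $B$ and $A+B=Z_{i-1}$ has entropy $h_{i-1}$, and $I(A;B\mid Z_{<i-1})=\delta_i$. Apply Lemma~\ref{lem:bsg} for each value of $Z_{<i-1}$ and average. This gives
\[\E_{z\sim Z_{<i}}\,\Delta\bigl((A\mid Z_{<i}=z);(B\mid Z_{<i}=z)\bigr)\le3\delta_i.\]
For each $z$, let $U_i$ be the subgroup that Theorem~\ref{thm:pfr} gives for this pair. Both inequalities now follow from \eqref{eq:ruzsa}, with $C_0=6C$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:average}]
The additive span of $\GL_t(\F)$ is the whole matrix ring. This is clear for $t=1$. For $t\ge2$, the span is a ring containing every multiple of every off-diagonal matrix unit. It follows that the additive span of $\Gamma$ contains every $\F$-linear map of $G$. So $0$ and $G$ are the only $\Gamma$-invariant subgroups.

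Fix $U'$, and define a function on subgroups by
\[\phi(U)=\E\log|U\cap gU'|-\frac{\log|U'|}{\log|G|}\log|U|.\]
For any subgroups $U_1,U_2,W$, we have $|U_1||U_2|=|U_1\cap U_2||U_1+U_2|$ and
\[|U_1\cap W|\,|U_2\cap W|\le|U_1\cap U_2\cap W|\,|(U_1+U_2)\cap W|.\]
Hence $\phi(U_1)+\phi(U_2)\le\phi(U_1\cap U_2)+\phi(U_1+U_2)$, and the sum of two maximizers of $\phi$ is a maximizer. As $\phi$ is $\Gamma$-invariant, its largest maximizer is an invariant subgroup. Since $\phi(0)=\phi(G)=0$, we get $\phi\le0$.

For the last claim, take $U'$ to be the line through a point of $X$, and note that $\Gamma$ permutes such lines transitively.
\end{proof}

Finally, we need a case of Marton's transportation inequality~\cite{marton}.

\begin{lem}\label{lem:coupling}
If a random $Y\in\F^K$ has entropy $K-\delta$, then it can be coupled with a uniform vector so that their expected Hamming distance is $O(\sqrt{K\delta})$.
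\end{lem}
\begin{proof}
Generate both vectors one coordinate at a time. Given the past, couple the distribution of $Y_i$ conditioned on $Y_{<i}$ optimally with the uniform distribution on $\F$. By Pinsker's inequality and concavity, the $i$-th coordinates differ with probability $O(\sqrt{1-H(Y_i\mid Y_{<i})})$. Summing over $i$ and applying Cauchy--Schwarz gives the claim.
\end{proof}

\section{Proofs for Section~\ref{sect:container}}\label{sect:containerproofs}

\begin{proof}[Proof of Lemma~\ref{lem:plunnecke}]
Choose a non-zero $\cY'\subseteq\cY$ that minimizes $K'=\dim\cY'\cA/\dim\cY'$, so $K'\le K$. We show that $\dim\cY'\cA\cC\le K'\dim\cY'\cC$ for every subspace $\cC$. The lemma then follows by taking $\cC$ to be successive powers of $\cA$.

We induct on $\dim\cC$, the case $\cC=0$ being trivial. Write $\cC=\cC_0\oplus\F z$, and let $\cY_0=\{y\in\cY':yz\in\cY'\cC_0\}$. Then
\[\dim\cY'\cC=\dim\cY'\cC_0+\dim\cY'-\dim\cY_0.\]
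Multiplication by $z$ maps $\cY'\cA$ onto $\cY'\cA\cC/\cY'\cA\cC_0$, and its kernel contains $\cY_0\cA$. By minimality, $\dim\cY_0\cA\ge K'\dim\cY_0$. Therefore
\begin{align*}
\dim\cY'\cA\cC&\le\dim\cY'\cA\cC_0+\dim\cY'\cA-\dim\cY_0\cA\\
&\le K'(\dim\cY'\cC_0+\dim\cY'-\dim\cY_0)=K'\dim\cY'\cC.\qedhere
\end{align*}
\end{proof}

\section{Proofs for Section~\ref{sect:sources}}\label{sect:sourceproofs}

\begin{proof}[Proof of Lemma~\ref{lem:polar}]
We may assume that the source is symmetric. Let $G=V^M$ and $\Gamma=\GL_n(\F)^k\times\GL_M(\F)$. In this proof we divide all entropies, Ruzsa distances and logarithms of group orders by $\log|G|=MN$.

Place an independent copy of the source at each index of $\Sigma^j$. This gives a tensor in $V_j\otimes G$ of rank at most $n^jR$. Obtain $Y$ by applying the invertible map
\[\kappa(z_0,z_1,\ldots,z_{n-1})=(z_0-z_1,z_1,\ldots,z_{n-1})\]
along each of the $j$ new axes, which preserves rank. Order $\Sigma^j$ lexicographically, and let $\theta_a=H(Y_a\mid Y_{<a})\in[0,1]$. By the chain rule, the average of the $\theta_a$ is at least $\theta$.

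The construction for $j+1$ applies $\kappa$, index by index, to $n$ independent copies of the construction for $j$. Let $\mu$ be the conditional distribution of $Y_a$ given $Y_{<a}$, viewed as a random distribution, and let $\mu'$ be an independent copy of $\mu$. With $\epsilon_a=\E\,\Delta(\mu;\mu')$, the definition of $\Delta$ and the chain rule give
\begin{equation}\label{eq:step}
\theta_{(a,0)}=\theta_a+\epsilon_a,\qquad\theta_{(a,1)}=\theta_a-\epsilon_a,\qquad\theta_{(a,i)}=\theta_a\quad(i\ge2).
\end{equation}

\underline{$\epsilon_a\ge c_0\theta_a(1-\theta_a)$, with $c_0=1/(4C+4)$:} Fix a distribution $\nu$ with $\E\,\Delta(\mu;\nu)\le\epsilon_a$. Some value of $\mu$ is within distance $\epsilon_a$ of $\nu$, so Theorem~\ref{thm:pfr} gives a fixed subgroup $U$ with $\Delta(\nu;U)\le C\epsilon_a$. Hence $\E\,\Delta(\mu;U)\le(C+1)\epsilon_a$.

The distribution of $Y$ is $\Gamma$-invariant, and so is that of $\mu$. The same bound therefore holds with $gU$ in place of $U$, for every $g\in\Gamma$. By the triangle inequality,
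\[\log|U|-\log|U\cap gU|=\Delta(U;gU)\le2(C+1)\epsilon_a.\]
Let $u=\log|U|\in[0,1]$. Averaging over $g$ and using Lemma~\ref{lem:average} gives $u(1-u)\le2(C+1)\epsilon_a$. By \eqref{eq:ruzsa}, also $|\theta_a-u|\le2(C+1)\epsilon_a$. The function $x(1-x)$ is 1-Lipschitz on $[0,1]$, so $\theta_a(1-\theta_a)\le4(C+1)\epsilon_a$.

\underline{The $\theta_a$ approach $0$ or $1$:} Let $f(x)=\sqrt{x(1-x)}$, so that $f''=-1/(4f^3)$ on $(0,1)$. Take $x\in(0,1)$ and $\epsilon=c_0f(x)^2$. On $[x-\epsilon,x+\epsilon]$ we have $f^2\le2f(x)^2$, and hence $f''\le-1/(12f(x)^3)$. It follows that
\[\frac{f(x+\epsilon)+f(x-\epsilon)}2\le\left(1-\frac{c_0^2}{24}\right)f(x).\]
By concavity this also holds for any larger $\epsilon$ with $x\pm\epsilon\in[0,1]$. If $\theta_a\in\{0,1\}$ then $\epsilon_a=0$. So by \eqref{eq:step}, increasing $j$ by one multiplies the average of $f(\theta_a)$ by at most $e^{-c}:=1-c_0^2/(12n)$. Since $\min(x,1-x)\le f(x)\le1$, we conclude that
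\[\sum_{a\in\Sigma^j}\min(\theta_a,1-\theta_a)\le e^{-cj}n^j.\]

Let $\Omega=\{a:\theta_a\ge1/2\}$. Then $|\Omega|\ge\sum_{a\in\Omega}\theta_a\ge(\theta-e^{-cj})n^j$. Finally, conditioning does not increase entropy, so
\[H\bigl((Y_a)_{a\in\Omega}\bigr)\ge\sum_{a\in\Omega}\theta_a\ge|\Omega|-e^{-cj}n^j.\qedhere\]
\end{proof}

\end{document}
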